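# Correlation decay in convex gradient fields without a maximum principle: a duplication approach

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study random fields $\phi$ on a $d$-dimensional lattice, with values in $\mathbb R^m$, whose energy is a uniformly convex function of their finite differences. For scalar fields with nearest-neighbour pair interactions, Delmotte and Deuschel proved that the covariance of two gradients at distance $|x|$ is $O(|x|^{-d})$. Their proof needs a maximum principle. When this principle fails, as it does in lattice elasticity, the bound has been available, to our knowledge, only in perturbative regimes. We remove this restriction in two steps.

(a) An exact identity. For every strongly log-concave measure $\mu\propto e^{-V}$ we construct a random probability measure $\rho$, with mean $\mu$, such that $\operatorname{Cov}_\mu(f,g)=\mathbb E\,\langle\rho(\nabla f),\rho(\nabla^2V)^{-1}\rho(\nabla g)\rangle$. Hence Gaussian measures are extremal for covariances under any convex constraint on the Hessian.

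(b) The optimal $|x|^{-d}$ bound for translation-invariant, uniformly convex gradient fields, for every $d\ge2$, every number of components, every finite range and every ellipticity ratio.

**Keywords:** Brascamp–Lieb inequality, decay of correlations, elliptic systems, gradient Gibbs measures, log-concavity.

## 1. Introduction

The covariance matrix of a Gaussian vector is the inverse of the Hessian of its potential. Several techniques carry part of this fact over to a measure $\mu\propto e^{-V}$ with $V$ strongly convex. The best known is the inequality of Brascamp and Lieb (1976),
$$\operatorname{Var}_\mu(f)\le\int\langle\nabla f,(\nabla^2V)^{-1}\nabla f\rangle\,d\mu. \tag{1.1}$$
It compares quadratic forms, so it does not show that the covariance of two distant coordinates is small. For that purpose the usual tool is the formula of Helffer and Sjöstrand (1994), in which the Hessian is evaluated along a diffusion.

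*Earlier work.* For scalar gradient fields, Naddaf and Spencer (1997) wrote this formula as the time integral of a heat kernel with random, time-dependent coefficients. Motivated by the dipole gas, Spencer conjectured pointwise bounds for the averaged second derivatives of that kernel. Delmotte and Deuschel (2005) proved them and deduced the $|x|^{-d}$ decay of gradient covariances. Their argument relies on the De Giorgi–Nash–Moser theory, which fails for systems. The extensions by Cotar and Deuschel (2012) and by Buchholz, Cotar and Schweiger (2026) cover some non-convex potentials, and they too pass through a random walk representation.

The results we know without such a representation are perturbative. Gawędzki and Kupiainen (1983) treat the dilute dipole gas by renormalization. Hilger (2020), building on Adams, Buchholz, Kotecký and Müller (2019), obtains the $|x|^{-d}$ decay at low temperature and small tilt, and explains that her proof extends to vector-valued, finite-range models. Dario and Wu (2024) analyse a vector-valued Helffer–Sjöstrand equation with small ellipticity contrast.

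For elliptic systems with stationary, *time-independent* coefficients, Conlon, Giunti and Otto (2017) proved the Delmotte–Deuschel bounds in $\mathbb R^d$, $d\geq 3$, at any contrast. Their introduction also recounts the history of Spencer's conjecture. However, the Helffer–Sjöstrand formula does not produce coefficients of that kind. Time-independent representations have been used for potentials that are mixtures of Gaussian ones; see Biskup and Kotecký (2007) and Biskup and Spohn (2011).

*The decay problem for systems.* Let $\mathbb T=(\mathbb Z/L\mathbb Z)^d$, with $d,L\ge2$, and let $|x|_\infty$ be the periodic sup-distance from $x$ to $0$. Fix a finite set $\mathcal R\subset\mathbb Z^d\setminus\{0\}$ containing the unit vectors $e_1,\dots,e_d$. Put $r_0=\max_{r\in\mathcal R}\max_i|r_i|$ and $N=m|\mathcal R|$. For $\phi:\mathbb T\to\mathbb R^m$ define
$$D\phi(x)=\big(\phi(x+r)-\phi(x)\big)_{r\in\mathcal R}\in\mathbb R^N .$$
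Given $W\in C^2(\mathbb R^N)$, the *gradient field* with interaction $W$ is the probability measure
$$\mu(d\phi)\propto e^{-V(\phi)}d\phi,\qquad V(\phi)=\sum_{x\in\mathbb T}W(D\phi(x)), \tag{1.2}$$
on the space of fields with $\sum_x\phi(x)=0$. We assume that, for some $\alpha,\beta>0$ and all fields $\phi,\psi$,
$$\|\nabla^2W\|\le\beta,\qquad \sum_x\big\langle D\psi(x),\nabla^2W(D\phi(x))D\psi(x)\big\rangle\ge\alpha\sum_x|D\psi(x)|^2. \tag{A}$$
Matrix norms are operator norms. Condition (A) holds in particular if $\alpha I\preceq\nabla^2W\preceq\beta I$. The problem is to decide whether (A) alone forces the $|x|^{-d}$ decay, uniformly in $L$.

*Aims and organization.*

(a) Section 2 describes a random measure $\rho$ obtained by repeatedly comparing two independent copies of a variable. In Section 3 we use it to write every covariance as an average of Gaussian covariances (Theorems 1 and 2).

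(b) In Section 4 we deduce that every field satisfying (A) has a time-independent representation (Proposition 1), and we answer the above question affirmatively (Theorem 3).

(c) Section 5 gives two other uses of the identity: the best possible decay bound for log-concave graphical models, and a criterion for positive association. Section 6 discusses the scope of the results.

The proofs are deferred to the Appendix.

## 2. A preliminary construction: iterated midpoints

In this section and the next, $\mathcal X$ is a Euclidean space of finite dimension $n$, and $\mu\propto e^{-V}$ is a probability measure on it with
$$V\in C^2(\mathcal X),\qquad \nabla^2V\succeq\alpha_0I\quad\text{for some }\alpha_0>0. \tag{2.1}$$
No upper bound on the Hessian is needed. We write $\nu(h)=\int h\,d\nu$, also for vector- or matrix-valued $h$.

If $Y,Y'$ are independent with law $\mu$, then
$$\operatorname{Cov}_\mu(f,g)=\tfrac12\,\mathbb E\big[(f(Y)-f(Y'))(g(Y)-g(Y'))\big].$$
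Given the midpoint of $Y$ and $Y'$, the right-hand side is again a covariance, now under the law of the half-difference. This step can be repeated.

**Definition 1.** Set $V_0=V$ and $\mu_0=\mu$. Given $M_1,\dots,M_{k-1}$, draw two independent points from $\mu_{k-1}$, let $M_k$ be their midpoint, and put
$$V_k(y)=V_{k-1}(M_k+y)+V_{k-1}(M_k-y),\qquad \mu_k\propto e^{-V_k}.$$
The *midpoint measure* $\rho$ of $\mu$ is the law of
$$M_1+\sum_{k\ge2}\varepsilon_kM_k,$$
where the sequence $(M_k)$ is held fixed and the $\varepsilon_k$ are independent fair signs.

Thus $\rho$ is a random probability measure. From now on $\mathbb E$ denotes expectation over $(M_k)$, and $\mathcal F_k=\sigma(M_1,\dots,M_k)$.

The passage from two points to their midpoint and half-difference has constant Jacobian. So $\mu_k$ is the conditional law of the half-difference, and for integrable $h$
$$\iint h(y,y')\,\mu_{k-1}(dy)\,\mu_{k-1}(dy')=\mathbb E\Big[\int h(M_k+y,M_k-y)\,\mu_k(dy)\,\Big|\,\mathcal F_{k-1}\Big]. \tag{2.2}$$

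Sums and differences of independent copies are a classical device for correlation inequalities; see Lebowitz (1974). They also serve to identify Gaussian extremizers, as in Lieb (1990), in Geng and Nair (2014) and, under Hessian bounds, in the work of Nakamura and Tsuji used by Milman (2025). Here we keep the whole sequence of conditionings, which yields an identity.

## 3. Covariances as averages of Gaussian covariances

Let $\mathcal W$ be the class of $f\in C^1(\mathcal X)$ such that $f$ and $|\nabla f|$ belong to $L^2(\mu)$.

**Theorem 1.** *Assume (2.1).*

*(a) Almost surely $\sum_k|M_k|<\infty$, so $\rho$ is well defined and has compact support. Its mean is $\mathbb E\rho=\mu$.*

*(b) For all $f,g\in\mathcal W$,*
$$\operatorname{Cov}_\mu(f,g)=\mathbb E\,\big\langle\rho(\nabla f),\ \rho(\nabla^2V)^{-1}\rho(\nabla g)\big\rangle. \tag{3.1}$$

*(c) If $S$ is a linear isometry of $\mathcal X$ with $V\circ S=V$, then the image of $\rho$ under $S$ has the same distribution as $\rho$.*

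**Remark 1.** The function $(u,H)\mapsto\langle u,H^{-1}u\rangle$ is jointly convex for positive definite $H$. Take $f=g$ in (3.1). Jensen's inequality for $\rho$ gives (1.1). When $\nabla^2V$ is integrable, Jensen's inequality for $\mathbb E$ gives the Cramér–Rao type bound $\operatorname{Var}_\mu(f)\ge\langle\mu(\nabla f),\mu(\nabla^2V)^{-1}\mu(\nabla f)\rangle$. So (3.1) is an equality lying between these two inequalities.

The matrix inverted in (3.1) is an average of Hessians of $V$. It therefore inherits every convex property that they share, such as sparsity, spectral bounds or divergence form. This leads to a mean value theorem.

**Theorem 2.** *Assume (2.1) and let $f,g\in\mathcal W$. Suppose that $\nabla^2V$ takes values in a convex set $\mathcal H$ of positive definite matrices, and that $\nabla f$ and $\nabla g$ take values in convex sets $A$ and $B$. Then*
$$\operatorname{Cov}_\mu(f,g)=\langle u,H^{-1}v\rangle\qquad\text{for some }u\in A,\ v\in B,\ H\in\mathcal H .$$

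Conversely, each number of this form is the covariance of two linear functions under the Gaussian law with precision matrix $H$. Thus, under convex constraints of this type, non-Gaussian measures and nonlinear functions produce no new values of the covariance.

## 4. Optimal decay for gradient fields

We return to the model (1.2). A field $a=(a(x))_{x\in\mathbb T}$ of symmetric $N\times N$ matrices is called *admissible* if
$$\|a(x)\|\le\beta\ \text{ for all }x,\qquad\langle D\psi,aD\psi\rangle\ge\alpha\|D\psi\|^2\ \text{ for all }\psi. \tag{4.1}$$
Here inner products and norms of fields are those of $\ell^2(\mathbb T)$. The operator $D^*aD$ is then invertible on the fields with zero sum, and $D^*$ maps into that space. So we can define the symmetric operator
$$K_a=D(D^*aD)^{-1}D^*\qquad\text{on }\ell^2(\mathbb T;\mathbb R^N).$$
Its blocks $K_a(x,y)$ are the mixed second differences of the Green function of $D^*aD$.

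**Proposition 1.** *Assume (A). Let $\rho$ be the midpoint measure of (1.2), and put*
$$a(x)=\int\nabla^2W(D\phi(x))\,\rho(d\phi).$$
*Then $a$ is almost surely admissible and its law is translation invariant. For all $C^1$ functions $\Phi,\Gamma$ on $\ell^2(\mathbb T;\mathbb R^N)$ with bounded gradients,*
$$\operatorname{Cov}_\mu\big(\Phi(D\phi),\Gamma(D\phi)\big)=\mathbb E\,\big\langle\rho(\nabla\Phi\circ D),\,K_a\,\rho(\nabla\Gamma\circ D)\big\rangle. \tag{4.2}$$

The decay problem is thereby reduced to a linear elliptic system with stationary, time-independent coefficients. Our main result follows.

**Theorem 3.** *Assume (A). There is a constant $C$, depending only on $d,m,\mathcal R,\alpha,\beta$, with the following properties. Let $F,G\in C^1(\mathbb R^N)$ satisfy $|\nabla F|\le1$ and $|\nabla G|\le1$.*

*(a) For every $x\in\mathbb T$,*
$$\big|\operatorname{Cov}_\mu\big(F(D\phi(0)),G(D\phi(x))\big)\big|\le C\,(1+|x|_\infty)^{-d}.$$

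*(b) Let $s\ge1$, and let $\Gamma$ be a $C^1$ function, with bounded gradient, of the variables $\{D\phi(x):|x|_\infty\ge s\}$. Then*
$$\big|\operatorname{Cov}_\mu\big(F(D\phi(0)),\Gamma(D\phi)\big)\big|\le C\,s^{-d/2}\,\mu\big(\|\nabla\Gamma\circ D\|^2\big)^{1/2}.$$

*(c) If $d\ge3$, then for all components $i,j$ and every $x\in\mathbb T$,*
$$\big|\operatorname{Cov}_\mu\big(\phi^i(0),\phi^j(x)\big)\big|\le C\,(1+|x|_\infty)^{2-d}.$$

The three exponents are those of the Gaussian free field, so they cannot be improved. Since $C$ does not depend on $L$, part (a) also holds for every infinite-volume limit of the law of $D\phi$. To see this, pass to the limit for bounded $F,G$ and then remove the truncation, using that $\mu(|D\phi(0)|^2)\le N/\alpha$ by (1.1).

*Three examples.* The Hessians of the following models have off-diagonal entries of no fixed sign in general.

1. **Coupled interfaces.** Any $W$ with $\alpha I\preceq\nabla^2W\preceq\beta I$ is allowed, however large $\beta/\alpha$ is. A tilt replaces $W$ by a translate, so the bounds are uniform in the tilt.

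2. **Anharmonic spring networks.** Take $m=d$, let $\mathcal R$ consist of the $e_i$ and the $e_i+e_j$ with $i<j$, and set $W(\xi)=\sum_rw_r(\langle r,\xi_r\rangle)$, with each $w_r''$ between two positive constants. Here $\nabla^2W$ is degenerate, but (A) follows from Parseval's identity. Indeed, at a frequency $k$ put $\delta_r=|1-e^{\mathrm i\langle k,r\rangle}|$ and choose $i$ maximizing $\delta_{e_i}$. For each $j\neq i$, one of $\delta_{e_j}$ and $\delta_{e_i+e_j}$ is at least $\delta_{e_i}/2$. The vectors so selected form a basis together with $e_i$, whence $\sum_r\delta_r^2|\langle r,v\rangle|^2\ge c\sum_r\delta_r^2|v|^2$.

3. **Dipoles with arbitrary orientations.** The sine-Gordon form of the lattice dipole gas has $m=1$, $\mathcal R=\{e_1,\dots,e_d\}$ and
$$W(\xi)=\tfrac12|\xi|^2-z\int\cos\langle\theta,\xi\rangle\,\nu(d\theta),$$
where $\nu$ is the law of a dipole moment. Condition (A) holds in the explicit range $|z|\,\|\int\theta\theta^\top d\nu\|<1$.

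## 5. Two further consequences of the identity

Our first application concerns graphical models. Let $\mathcal X=\prod_{i\in I}\mathbb R^{n_i}$, where $I$ is the vertex set of a finite graph. Suppose that $\nabla_i\nabla_jV=0$ whenever $i$ and $j$ are distinct and not adjacent, and that $\alpha I\preceq\nabla^2V\preceq\beta I$ with $\kappa=\beta/\alpha>1$.

For 1-Lipschitz functions of two vertices at distance $r$, Gottwald, Liu, Marzouk, Reich and Tong (2025) bound the covariance by $\alpha^{-1}(1-1/\kappa)^r$. This gives a correlation length of order $\kappa$. For Gaussian laws the order is $\sqrt\kappa$, by Demko, Moss and Smith (1984). The Gaussian bound turns out to hold in general, including its constant.

**Proposition 2.** *In this setting, let $f,g\in\mathcal W$ depend on two sets of vertices at graph distance at least $r\ge1$. Then*
$$|\operatorname{Cov}_\mu(f,g)|\le\frac{(1+\sqrt\kappa)^2}{2\beta}\left(\frac{\sqrt\kappa-1}{\sqrt\kappa+1}\right)^{r}\mu(|\nabla f|^2)^{1/2}\,\mu(|\nabla g|^2)^{1/2}.$$
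*For all $0<\alpha<\beta$ and every integer $r\geq1$, equality is attained by the two end coordinates of a Gaussian vector on a path with $r+1$ vertices.*

Our second application concerns signs. A measure on $\mathbb R^n$ is *associated* if any two bounded, coordinatewise nondecreasing Borel functions have nonnegative covariance.

**Proposition 3.** *Let $\mathcal H$ be a convex set of positive definite $n\times n$ matrices. All measures satisfying (2.1) whose Hessians lie in $\mathcal H$ are associated if and only if $H^{-1}$ has nonnegative entries for every $H\in\mathcal H$.*

When $\mathcal H$ is a single matrix this is the theorem of Pitt (1982). When $\mathcal H$ consists of matrices with nonpositive off-diagonal entries, it is the strongly log-concave case of the inequality of Fortuin, Kasteleyn and Ginibre (1971). Sufficient conditions covering both cases were obtained with monotone diffusions by Herbst and Pitt (1991) and Bakry and Michel (1992). The condition in Proposition 3 is also necessary.

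## 6. Conclusions: scope and limitations

1. For translation-invariant, uniformly convex gradient fields, the optimal decay of correlations requires neither a maximum principle nor a small parameter.

2. Translation invariance is used only to average the Green function estimate over the environment. Some averaging is needed at that step, since such pointwise estimates fail for individual coefficient fields; see Conlon, Giunti and Otto (2017, Remark 1).

3. Theorem 3 gives upper bounds. It does not identify the leading term of the covariance, which Hilger (2020) does in her perturbative regime. We prove no mixing property of the environment $a$, and no estimate on the time-dependent heat kernel.

*A closing comment.* The strong convexity of $V$ is what allows us to exchange limit and expectation in the proof of (3.1). We make no claim for non-convex energies.

## Appendix: auxiliary lemmas and proofs

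Theorem 3 requires three lemmas on linear problems. The first two are lattice versions of estimates of Conlon, Giunti and Otto (2017), and they follow the same plan: a deterministic Hilbert–Schmidt bound, followed by stationarity. Since those results are stated in the continuum, we give full proofs. The iteration of the Caccioppoli and Poincaré inequalities in Lemma 1 is the one used by Bebendorf and Hackbusch (2003).

Throughout, $C$ denotes constants depending only on $d,m,\mathcal R,\alpha,\beta$. We write $B_s(x)=\{y:|y-x|_\infty\le s\}$, $B_s=B_s(0)$ and $\|\xi\|_A^2=\sum_{x\in A}|\xi(x)|^2$. Given an admissible $a$, a field $u:\mathbb T\to\mathbb R^m$ is *harmonic in $A$* if $D^*aDu=0$ on $A$. Define
$$\lambda_R(x)=\sup\big\{|Du(x)|:\ u\text{ harmonic in }B_{3R}(x),\ \|Du\|_{B_{3R}(x)}\le1\big\}.$$
This is a semialgebraic, hence Borel, function of $a$.

**Lemma 1.** *Let $a$ be admissible and let $R=2^J$, with $J\ge0$ an integer and $4R<L$. Then $\sum_{x\in B_R}\lambda_R(x)^2\le C$.*

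*Proof.* Let $\mathcal E$ be the space of restrictions $Du|_{B_{2R}}$ with $u$ harmonic in $B_{2R}$, equipped with the norm $\|\cdot\|_{B_{2R}}$. Let $P:\mathcal E\to\ell^2(B_R;\mathbb R^N)$ be the restriction map, and let $(\xi_i)$ be an orthonormal basis of $\mathcal E$. For $x\in B_R$ we have $B_{2R}\subset B_{3R}(x)$, so $\lambda_R(x)^2\le\sum_i|\xi_i(x)|^2$. Summing over $x$, we see that it suffices to bound the Hilbert–Schmidt norm of $P$.

*Step 1: a subspace of small codimension.* Fix an integer $1\le\ell\le R$. Split $\{-2R,\dots,2R\}$ into intervals with between $\ell$ and $2\ell$ points. Their products partition $B_{2R}$ into at most $(5R/\ell)^d$ cells. Let $\mathcal E_\ell\subset\mathcal E$ be the subspace arising from those harmonic $u$ that sum to zero on every cell. Its codimension is at most $m(5R/\ell)^d$. For such $u$, the discrete Poincaré inequality on each cell gives
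$$\|u\|_{B_s}\le C\ell\,\|Du\|_{B_{s+2\ell}}\qquad\text{whenever }s+2\ell\le2R. \tag{A.1}$$

*Step 2: a Caccioppoli estimate.* Keep such a $u$. Let $t\ge\ell+r_0$ and $s\ge0$ be integers with $s+4t\le2R$, and put $Q=\|Du\|_{B_{s+4t}}$. The function
$$\eta(x)=\min\{1,\ (s+2t-|x|_\infty)_+/t\}$$
equals $1$ on $B_{s+t}$, vanishes outside $B_{s+2t}$, and is $1/t$-Lipschitz. For $p=1,2$ write $D(\eta^pu)=\eta^pDu+\omega_p$. The components of $\omega_p(x)$ are $(\eta^p(x+r)-\eta^p(x))\,u(x+r)$. Such a component vanishes unless both $x$ and $x+r$ lie in $B_{s+2t+r_0}$. Since $r_0+2\ell\le2t$, inequality (A.1) yields
$$\|\omega_p\|\le Ct^{-1}\|u\|_{B_{s+2t+r_0}}\le C(\ell/t)\,Q .$$
As $u$ is harmonic on the support of $\eta$, we have $\langle D(\eta^2u),aDu\rangle=0$. Therefore
$$\langle\eta Du,a\,\eta Du\rangle=-\langle\omega_2,aDu\rangle\le C(\ell/t)\,Q^2 .$$
Now $D(\eta u)=Du$ on $B_s$. Applying (4.1) to $\psi=\eta u$ gives
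$$\alpha\|Du\|_{B_s}^2\le\langle\eta Du+\omega_1,\ a(\eta Du+\omega_1)\rangle\le C(\ell/t)\,Q^2 .$$
Choose $t=t_0\ell$, where $t_0\ge1+r_0$ is a sufficiently large integer constant. Then $\|Du\|_{B_s}\le\frac12\|Du\|_{B_{s+4t}}$. Iterating from $s=R$, we find that the norm of $P$ on $\mathcal E_\ell$ is at most $2^{-\lfloor R/(4t_0\ell)\rfloor}$.

*Step 3: summing the singular values.* Take $\ell=2^{J-j}$ for $j=0,\dots,J$. By the min–max principle, at most $n_j=m(5\cdot2^j)^d$ singular values of $P$ exceed $\epsilon_j=2^{-\lfloor2^j/(4t_0)\rfloor}$. All singular values are at most $1$, and there are at most $N(5R)^d$ of them. Hence
$$\|P\|_{HS}^2\le n_0+\sum_{j=0}^{J-1}n_{j+1}\epsilon_j^2+N(5\cdot2^J)^d\epsilon_J^2\le C.\qquad\square$$

**Lemma 2.** *Let $a$ be a random admissible field with translation-invariant law. For $s\ge1$ let $\theta_s$ be the supremum of $|K_a\xi(0)|$ over all $\xi$ supported in $\{|x|_\infty\ge s\}$ with $\|\xi\|\le1$. Then*
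$$\mathbb E\,\theta_s^2\le Cs^{-d},\qquad \mathbb E\,\|K_a(x,0)\|\le C(1+|x|_\infty)^{-d}.$$

*Proof.* Given $\xi$, let $u=(D^*aD)^{-1}D^*\xi$, so that $K_a\xi=Du$. From $\alpha\|Du\|^2\le\langle Du,aDu\rangle=\langle Du,\xi\rangle$ we get $\|K_a\|\le1/\alpha$. This proves both bounds when $s$, respectively $|x|_\infty$, is at most $6+r_0$. Also, $\theta_s=0$ for $s>L/2$.

Let $6+r_0<s\le L/2$, and let $R$ be the largest power of two with $6R+r_0<s$. Then $R\ge s/(12+r_0)$ and $4R<L$. By translation invariance $\mathbb E\lambda_R(x)^2$ does not depend on $x$, so Lemma 1 gives
$$\mathbb E\,\lambda_R(x)^2\le CR^{-d}\le Cs^{-d}. \tag{A.2}$$
If $\xi$ vanishes on $B_{3R+r_0}$, then $D^*\xi$ vanishes on $B_{3R}$, and $u$ is harmonic there. Consequently
$$|K_a\xi(0)|\le\alpha^{-1}\lambda_R(0)\,\|\xi\|. \tag{A.3}$$
Together with (A.2), this proves the first bound.

For the second bound take $s=|x|_\infty$. The box $B_{3R}(x)$ is disjoint from $B_{3R+r_0}$, so (A.3) holds for every $\xi$ supported in $B_{3R}(x)$. Let $\zeta$ be supported at the origin. Since $K_a$ is symmetric, duality gives
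$$\|K_a\zeta\|_{B_{3R}(x)}\le\alpha^{-1}\lambda_R(0)\,\|\zeta\|.$$
Moreover $K_a\zeta=Dv$, where $v=(D^*aD)^{-1}D^*\zeta$ is harmonic in $B_{3R}(x)$. It follows that
$$\|K_a(x,0)\|\le\alpha^{-1}\lambda_R(0)\,\lambda_R(x).$$
The Cauchy–Schwarz inequality and (A.2) finish the proof. $\square$

**Lemma 3.** *Let $p$ be an integer with $2\le p\le d$. Suppose that $h:\mathbb T\to\mathbb R$ has zero sum and that $|h(x)-h(x')|\le(1+|x|_\infty)^{-p}$ for all nearest neighbours $x,x'$. Then $|h(x)|\le C(1+|x|_\infty)^{1-p}$.*

*Proof.* Let $z=(\lfloor L/2\rfloor,\dots,\lfloor L/2\rfloor)$. Starting from $x$, move a coordinate that attains $|x|_\infty$ away from $0$ until its distance to $0$ is $\lfloor L/2\rfloor$. Then reach $z$ in at most $dL$ further steps, staying at that distance from the origin. Summing the increments gives
$$|h(x)-h(z)|\le C(1+|x|_\infty)^{1-p}+CL^{1-p}\le C(1+|x|_\infty)^{1-p}.$$
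Average this over $x$. Since $h$ has zero sum and $p-1<d$, we obtain $|h(z)|\le CL^{1-p}$, and the claim follows. $\square$

### Proofs of the theorems and propositions

**Proof of Theorem 1.** For a continuous function $h$ on $\mathcal X$, with scalar, vector or matrix values, define $A_0h=h$ and
$$A_kh(y)=\tfrac12\big[A_{k-1}h(M_k+y)+A_{k-1}h(M_k-y)\big].$$
By induction, for $k\ge1$, $A_kh(y)$ is the average of
$$h(M_1+\varepsilon_2M_2+\dots+\varepsilon_kM_k+\varepsilon y)$$
over all choices of signs. Differentiating the recursion for $V_k$ twice gives
$$\nabla^2V_k=2^kA_k(\nabla^2V)\succeq2^k\alpha_0I. \tag{A.4}$$

(a) For $k\ge1$ the measure $\mu_k$ is even. By (A.4) and (1.1), applied to the coordinate functions,
$$\int|y|^2\,\mu_k(dy)\le n\,2^{-k}/\alpha_0. \tag{A.5}$$
Hence $\mathbb E|M_{k+1}|^2\le n2^{-k}/\alpha_0$ for $k\geq1$, and $\mathbb E\sum_k|M_k|<\infty$.

Let $h$ be bounded and 1-Lipschitz. By (2.2), $\mathbb E\,\mu_k(A_kh)=\mu(h)$ for all $k$. On the other hand,
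$$|A_kh(y)-\rho(h)|\le|y|+\sum_{j>k}|M_j|.$$
Letting $k\to\infty$ and using (A.5), we get $\mathbb E\rho(h)=\mu(h)$. Such functions determine a probability measure, so $\mathbb E\rho=\mu$.

(b) Suppose first that $|\nabla f|\le1$ and $|\nabla g|\le1$. Put $f_0=f$ and
$$f_k(y)=\tfrac12\big[f_{k-1}(M_k+y)-f_{k-1}(M_k-y)\big],$$
and define $g_k$ in the same way. For $k\ge1$ the function $f_k$ is odd, so $\mu_k(f_k)=0$. Also $\nabla f_k=A_k(\nabla f)$, by induction. Apply (2.2) to
$$h(y,y')=\tfrac12\big(f_{k-1}(y)-f_{k-1}(y')\big)\big(g_{k-1}(y)-g_{k-1}(y')\big).$$
The result is
$$\operatorname{Cov}_{\mu_{k-1}}(f_{k-1},g_{k-1})=2\,\mathbb E\big[\mu_k(f_kg_k)\,\big|\,\mathcal F_{k-1}\big]=2\,\mathbb E\big[\operatorname{Cov}_{\mu_k}(f_k,g_k)\,\big|\,\mathcal F_{k-1}\big].$$
Therefore, for every $k\ge1$,
$$\operatorname{Cov}_\mu(f,g)=\mathbb E\,c_k,\qquad c_k=2^k\mu_k(f_kg_k). \tag{A.6}$$
Since $|f_k(y)|$ and $|g_k(y)|$ are at most $|y|$, inequality (A.5) shows that $|c_k|\le n/\alpha_0$.

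We now find the limit of $c_k$. Define
$$U_k(z)=V_k(2^{-k/2}z)-V_k(0),\qquad F_k(z)=2^{k/2}f_k(2^{-k/2}z),\qquad G_k(z)=2^{k/2}g_k(2^{-k/2}z),$$
so that
$$c_k=\frac{\int F_kG_k\,e^{-U_k}\,dz}{\int e^{-U_k}\,dz}.$$
Fix a realization with $\sum_k|M_k|<\infty$. For every continuous $h$, uniform continuity on compact sets gives $A_kh(2^{-k/2}z)\to\rho(h)$, locally uniformly in $z$. In particular, writing $H=\rho(\nabla^2V)$,
$$\nabla^2U_k(z)=A_k(\nabla^2V)(2^{-k/2}z)\to H,\qquad\nabla F_k(z)=A_k(\nabla f)(2^{-k/2}z)\to\rho(\nabla f),$$
locally uniformly, and likewise for $G_k$. The functions $U_k$, $\nabla U_k$, $F_k$ and $G_k$ vanish at the origin. Hence
$$U_k(z)\to\tfrac12\langle z,Hz\rangle,\qquad F_k(z)\to\langle\rho(\nabla f),z\rangle,\qquad G_k(z)\to\langle\rho(\nabla g),z\rangle .$$
Moreover $U_k(z)\ge\alpha_0|z|^2/2$ and $|F_k(z)G_k(z)|\le|z|^2$. By dominated convergence in $z$,
$$c_k\to\langle\rho(\nabla f),H^{-1}\rho(\nabla g)\rangle\qquad\text{a.s.}$$
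Bounded convergence in (A.6) now gives (3.1). By homogeneity, it holds for all $C^1$ functions with bounded gradients.

Finally, $\|H^{-1}\|\le1/\alpha_0$, and $\mathbb E|\rho(\nabla f)|^2\le\mu(|\nabla f|^2)$ by (a). So both sides of (3.1) are continuous bilinear forms on $\mathcal W$ for the norm $\mu(f^2+|\nabla f|^2)^{1/2}$. Multiplying by smooth cutoffs, we can approximate any element of $\mathcal W$ in this norm by compactly supported $C^1$ functions. This proves (b).

(c) If $M_1,\dots,M_k$ are replaced by $SM_1,\dots,SM_k$, then by induction $V_k$ is replaced by $V_k\circ S^{-1}$, and $\mu_k$ by its image under $S$. As $\mu_0$ is $S$-invariant, the sequences $(SM_k)$ and $(M_k)$ have the same law. The claim follows from the definition of $\rho$. $\square$

**Proof of Theorem 2.** In finite dimension, the mean of an integrable variable with values in a convex set belongs to that set, whether or not the set is closed. Thus $\rho(\nabla f)\in A$, $\rho(\nabla g)\in B$ and $\rho(\nabla^2V)\in\mathcal H$ almost surely. The numbers $\langle u,H^{-1}v\rangle$ with $(u,v,H)\in A\times B\times\mathcal H$ form an interval, being the continuous image of a convex set. The integrand in (3.1) lies in this interval, and so does its mean. $\square$

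**Proof of Proposition 1.** Let $\mathcal X$ be the space of fields with zero sum. On $\mathcal X$ the map $\psi\mapsto\|D\psi\|$ is a norm, so (A) implies (2.1). The value of $\alpha_0$ depends on $L$, but it does not appear in (3.1).

Put $a_\phi(x)=\nabla^2W(D\phi(x))$. Then $\nabla^2V(\phi)=D^*a_\phi D$, and each $a_\phi$ is admissible by (A). Conditions (4.1) are preserved by averaging. Hence $a$ is admissible and $\rho(\nabla^2V)=D^*aD$. The gradient of $\Phi\circ D$ on $\mathcal X$ is $D^*(\nabla\Phi\circ D)$, so (4.2) is a case of (3.1).

Lattice translations are linear isometries of $\mathcal X$ that preserve $V$. By Theorem 1(c), they preserve the law of $a$. $\square$

**Proof of Theorem 3.** (a) Use (4.2) with $\Phi(\xi)=F(\xi(0))$ and $\Gamma(\xi)=G(\xi(x))$. The two averaged gradients are supported at $0$ and at $x$, and their norms are at most $1$. So the absolute value of the covariance is at most $\mathbb E\|K_a(x,0)\|$, and Lemma 2 applies.

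(b) Now $\xi=\rho(\nabla\Gamma\circ D)$ is supported in $\{|x|_\infty\ge s\}$. By (4.2), the absolute value of the covariance is at most $\mathbb E(\theta_s\|\xi\|)$. Theorem 1(a) gives $\mathbb E\|\xi\|^2\le\mu(\|\nabla\Gamma\circ D\|^2)$. We conclude by the Cauchy–Schwarz inequality and Lemma 2.

(c) Put $c(x)=\operatorname{Cov}_\mu(\phi^i(0),\phi^j(x))$ and $h_k(x)=c(x+e_k)-c(x)$. By translation invariance,
$$h_k(x-e_l)-h_k(x)=\operatorname{Cov}_\mu\big(\phi^i(e_l)-\phi^i(0),\ \phi^j(x+e_k)-\phi^j(x)\big),$$
which is $O((1+|x|_\infty)^{-d})$ by (a). Each $h_k$ has zero sum, so Lemma 3 with $p=d$ gives $|h_k(x)|\le C(1+|x|_\infty)^{1-d}$. The function $c$ also has zero sum, because $\phi$ does. A second use of Lemma 3, with $p=d-1\ge2$, gives the result. $\square$

**Proof of Proposition 2.** We use Chebyshev's formula; see Demko, Moss and Smith (1984). It states that the error of best uniform approximation of $1/t$ on $[\alpha,\beta]$ by polynomials of degree less than $r$ is
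$$E_r=\frac{(1+\sqrt\kappa)^2}{2\beta}\left(\frac{\sqrt\kappa-1}{\sqrt\kappa+1}\right)^r.$$
Let $q$ be the best polynomial. The matrix $H=\rho(\nabla^2V)$ has spectrum in $[\alpha,\beta]$, and its blocks vanish for distinct non-adjacent vertices. So $q(H)$ does not connect vertices at distance $r$ or more. With $u=\rho(\nabla f)$ and $v=\rho(\nabla g)$ we obtain
$$|\langle u,H^{-1}v\rangle|=|\langle u,(H^{-1}-q(H))v\rangle|\le E_r|u||v|.$$
The inequality follows from Theorem 1 and the Cauchy–Schwarz inequality.

For the equality case, the alternation theorem provides points $t_0<\dots<t_r$ in $[\alpha,\beta]$ and a sign $\sigma$ such that $1/t_j-q(t_j)=\sigma(-1)^jE_r$. Let $w$ be the probability measure on these points with weights $w_j\propto\prod_{i\ne j}|t_j-t_i|^{-1}$.

Divided differences of order $r$ annihilate polynomials of degree less than $r$. Hence the function $t_j\mapsto(-1)^j$ is orthogonal to these polynomials in $L^2(w)$. It has norm one, so it is, up to sign, the orthonormal polynomial of degree $r$. In the basis of orthonormal polynomials, multiplication by $t$ is a symmetric tridiagonal matrix $H$ with spectrum $\{t_j\}$, and
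$$|(H^{-1})_{0r}|=\Big|\sum_jw_j(-1)^j\big(1/t_j-q(t_j)\big)\Big|=E_r .$$
The Gaussian law with precision matrix $H$ is the required example. $\square$

**Proof of Proposition 3.** For necessity, consider the coordinate functions under the Gaussian law with precision matrix $H$, and approximate them by truncations.

For sufficiency, apply Theorem 2 with $A=B=[0,\infty)^n$. It gives nonnegative covariance for nondecreasing $C^1$ functions with bounded gradients. By mollification, the same holds for all bounded continuous nondecreasing functions. This property implies association, by Esary, Proschan and Walkup (1967, Theorem 3.3). $\square$
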